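\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{quest}[thm]{Question}

\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Constructing pseudo-Anosov flows]{Constructing pseudo-Anosov flows from taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed orientable hyperbolic 3-manifold with a coorientable taut foliation carries a pseudo-Anosov flow. This is the existence part of a conjecture of Thurston and Calegari. The flow is built from a single lamination associated to the leftmost universal circle of the foliation.
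\end{abstract}

\maketitle

\section{Introduction}

By work of Fried \cite{Fri83} and Brunella \cite{Bru95}, a transitive pseudo-Anosov flow has a Birkhoff section, and so comes from a surface homeomorphism by suspension and Dehn surgery. Tsang \cite{Tsa22} showed that two surgery curves suffice. Results of this kind apply to a given 3-manifold only once it is known to carry a flow. The expected source of flows is described by the following conjecture; see also \cite[Conjecture 0.3]{MZ26}.

\begin{conj}[Thurston, Calegari {\cite{Thu97,Cal06}}] \label{conj:CT}
Let $\F$ be a cooriented taut foliation on a closed oriented hyperbolic 3-manifold $M$. Then $M$ carries a pseudo-Anosov flow, which can be chosen almost transverse to $\F$.
\end{conj}

In this paper we prove the first assertion.

\begin{thm} \label{thm:main}
Let $M$ be a closed orientable hyperbolic 3-manifold that admits a coorientable taut foliation. Then $M$ carries a transitive pseudo-Anosov flow.
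\end{thm}

We do not prove almost transversality. We obtain the following homotopical substitute, whose hypothesis always holds on a rational homology sphere.

\begin{thm} \label{thm:positive}
Suppose in addition that the cooriented taut foliation $\F$ has no transverse invariant measure. Then the flow can be chosen so that each closed orbit has a positive multiple that is freely homotopic to a positive transversal of $\F$.
\end{thm}

Combining Theorem \ref{thm:main} with \cite[Theorem 1.2]{Tsa22} gives a surgery description of these manifolds.

\begin{cor}
Every $M$ as in Theorem \ref{thm:main} has an open book decomposition with two binding components whose page is a Birkhoff section of a pseudo-Anosov flow on $M$.
\end{cor}

\subsection{Context}

Conjecture \ref{conj:CT} generalizes Thurston's theorem that a hyperbolic surface bundle has pseudo-Anosov monodromy. Gabai and Mosher \cite{Mos96} treated finite depth foliations, which exist exactly when $b_1(M)>0$. Thurston, Calegari, and Fenley \cite{Thu97,Cal00,Fen02} treated $\R$-covered foliations, and Calegari \cite{Cal03} extended this theory to one-sided branching. Of these results we use only the $\R$-covered case. In a parallel direction, Frankel and Landry \cite{FL25} produce pseudo-Anosov flows from quasigeodesic flows.

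For a general taut foliation, the closest earlier result is due to Calegari \cite{Cal06}. Unless $\F$ is an Anosov foliation, he constructs two very full genuine laminations transverse to it. These are the candidates for the stable and unstable laminations of the flow, but it is not shown there that they are transverse to each other or that they come from a flow. The relation between flows and universal circles is studied further in \cite{LMT25,Buc26}.

\subsection{The leftmost universal circle}

A universal circle assembles the ideal boundaries of all leaves of $\wt\F$ into one circle. As a leaf moves upwards, intervals of its ideal boundary are born and die. When one interval dies at the point where another is born, their order has to be chosen. The construction of Thurston and Calegari--Dunfield \cite{CD03} always puts the dead interval on the left.

Our main observation is that this choice constrains Calegari's laminations. Consider one of them, $\Lambda$, which meets each leaf of $\wt\F$ in geodesics. If two generic leaves of $\wt\Lambda$ give asymptotic geodesics in one leaf of $\wt\F$, then they do so in all higher leaves that they both meet.

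\subsection{Method of constructing the flow}

We work with $\Lambda$ alone. Each leaf $A$ of $\wt\Lambda$ is a hyperbolic plane, foliated by its intersections with $\wt\F$. We show that as one descends through $\wt\F$, these lines converge to a single ideal point $\xi(A)$. By the observation above, any point where $A$ is far from a neighboring leaf can be joined to low lines through such points. Hence $A$ separates from its neighbors only in the direction of $\xi(A)$, as an unstable leaf should.

We then flow along the geodesics that emanate from $\xi(A)$. A second use of the observation shows that the closed orbits around each complementary region of $\Lambda$ run in the same direction. The complementary regions can therefore be collapsed, and the result is an expansive flow on $M$.

Foliations of hyperbolic leaves by curves with a common ideal point have been used to recognize Anosov dynamics in \cite{Cal06,BFP23,CF23}. The last step follows the familiar passage between attractors and pseudo-Anosov flows \cite{Chr93,Mos96}.

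\subsection{Outline of the paper}

Section \ref{sec:background} collects background. Section \ref{sec:circle} constructs the universal circle in the form we need, and Section \ref{sec:lamination} constructs the lamination. We define the flow on the lamination in Section \ref{sec:flow} and study the complementary regions in Section \ref{sec:regions}. The theorems are proved in Section \ref{sec:collapse}. Section \ref{sec:questions} lists some questions.

{\bf Notational conventions.}
\begin{itemize}
\item $M$ is a closed oriented hyperbolic 3-manifold, and $G=\pi_1(M)$.
\item A tilde denotes a lift to the universal cover $\wt M$.
\item A \emph{gap} of a closed subset of a circle is a component of its complement. Two such subsets are \emph{unlinked} if each lies in the closure of a gap of the other.
\end{itemize}

\section{Background} \label{sec:background}

\subsection{Pseudo-Anosov flows}

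See \cite[Section 2.1]{Tsa22} for the definition of a pseudo-Anosov flow. A flow without fixed points is \emph{expansive} if two points whose orbits stay sufficiently close for all time, after reparametrization, must lie on a short orbit segment.

\begin{thm}[{\cite{IM90,Pat93}}] \label{thm:expansive}
An expansive flow without fixed points on a closed 3-manifold is a topological pseudo-Anosov flow.
\end{thm}

On an atoroidal manifold such a flow is transitive \cite{Mos92}, hence orbit equivalent to a pseudo-Anosov flow in the smooth sense \cite{Sha20,AT24}.

\subsection{Taut foliations}

Let $\F$ be a cooriented taut foliation on $M$. We may assume that its leaves are smooth \cite{Cal01} and carry a continuous family of hyperbolic metrics \cite{Can93}. We call the leaves of $\wt\F$ \emph{levels}. Each level $\lambda$ is a uniformly properly embedded plane, meets a foliation chart at most once, and has an oriented ideal circle $\partial\lambda$. These circles form a bundle over the leaf space $L$, topologized using the leafwise unit tangent bundle.

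The space $L$ is a simply connected, possibly non-Hausdorff, oriented 1-manifold. Write $\lambda<\mu$ if a positive transversal runs from $\lambda$ to $\mu$. Let $L^+(\lambda)$ and $L^-(\lambda)$ be the positive and negative sides of $\lambda$ in $L$, both including $\lambda$.

A \emph{lower corner} is a pair of distinct levels that are both limits of one decreasing family of levels. \emph{Upper corners} are defined symmetrically. Any two levels are joined by a unique \emph{broken path}, made of finitely many compact intervals with jumps across corners. We use two consequences of this.
\begin{itemize}
\item The intersection of two connected open subsets of $L$ is connected.
\item If $\mu\in L^+(\lambda)$ and $\mu\not\geq\lambda$, then there is a lower corner $(\rho,\rho')$ with $\lambda\leq\rho$ and $\mu\in L^-(\rho')$.
\end{itemize}

If there are no corners, $\F$ is \emph{$\R$-covered}.

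\begin{thm}[{\cite{Cal00,Fen02}}] \label{thm:Rcovered}
If $\F$ is $\R$-covered, then it is transverse to a pseudo-Anosov flow.
\end{thm}

\subsection{Markers}

Let $\mathcal K$ be $\F$ or an essential lamination with hyperbolic leaves. Fix a small $\varepsilon>0$. A \emph{marker} over a compact transversal $\tau\subset\wt M$ is a leafwise geodesic ray along which the holonomy transport of $\tau$ is always defined and has length less than $\varepsilon$. It determines an ideal endpoint in each leaf meeting $\tau$, depending continuously on the leaf. Two markers with the same endpoint in one leaf have the same endpoint in every leaf that they share. See \cite[Sections 5, 6]{CD03}.

We need a variant of the leaf pocket theorem of \cite{CD03}.

\begin{lemma} \label{lem:markers}
Suppose that each minimal set of $\mathcal K$ either has no transverse invariant measure, or is a compact leaf with trivial holonomy on one side. Let $\lambda$ be a leaf of $\wt{\mathcal K}$ and $W\subset\partial\lambda$ an open arc. Then some transversal whose interior meets $\lambda$ carries uncountably many markers with distinct endpoints in $W$.
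\end{lemma}

\begin{proof}
Call a transversal \emph{rich} if it carries uncountably many markers with distinct endpoints. We first show that each minimal set $K$ meets the interior of a rich transversal.

Suppose $K$ is a compact leaf. Choose a free subgroup of rank three in $\pi_1(K)$, acting on a small transversal $[0,x]$ on the side where the holonomy may be nontrivial. At any point of the transversal, each generator or its inverse does not move the point away from $0$. So a reduced word can always be extended in at least two ways without lengthening the transversal. This gives a Cantor set of markers.

Suppose $K$ has no invariant measure. Then some holonomy carries an interval of $K$ into its own interior; compare \cite{Sac65}. (Otherwise, by minimality, only finitely many disjoint holonomy copies of an interval fit in a compact transversal. Normalized counts of copies of smaller and smaller intervals then subconverge to an invariant measure.) Iterating, we find a leafwise closed geodesic $c$ through a point $y\in K$, and a small transversal $\tau\not\ni y$ whose interior meets $K$, such that the holonomy of $c^n$ contracts $\tau$ to $y$.

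By minimality there is a leafwise path $k$ from $y$ to the interior of $\tau$. Lift $c$ and $k$, and continue $k$ by the ray that follows $c$ forever. This ray is asymptotic in $\wt M$ to a lift of $c$ in a different leaf. Distinct lifts of $c$ are not asymptotic, so the endpoint of the ray is neither end of the original lift. Hence for large $N$, the leafwise paths following
\[c^{n_1}kc^{n_2}k\cdots,\qquad n_i\in\{N,2N\},\]
are uniform quasigeodesics with distinct endpoints. The transversal $\tau$ stays short along them. Near the copies of $k$, where these paths deviate from geodesics, its length tends to $0$ as $N\to\infty$. So $\tau$ is rich.

It follows that every leaf meets the interior of a rich transversal. By compactness, every point of $\mathcal K$ is within bounded leafwise distance of the interior of one of finitely many rich transversals. Each of these carries two uncountable families of markers at a definite visual angle from each other. Apply this at a point of $\lambda$ far out towards $W$. One of the two families has all its endpoints in $W$.
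\end{proof}

Until the final proof in Section \ref{sec:collapse}, we assume that $\F$ satisfies the hypothesis of Lemma \ref{lem:markers} and has a lower corner.

\section{The leftmost universal circle} \label{sec:circle}

The construction in this section is that of \cite[Section 6]{CD03}, with one change. We use only markers that are accumulated on both sides, so that no section can branch off a marker. Since this matters for Proposition \ref{prop:circle}(4), we go through the argument.

\subsection{Special sections}

Replace each $\partial\lambda$ by its universal cover. This gives a bundle of oriented lines over $L$, with deck translation written $z\mapsto z+1$. `Left' means smaller. We regard markers as sections of this bundle over compact intervals.

\begin{defn}
A marker is \emph{regular} if it belongs to a family of markers over one interval in which every member is a uniform limit of other members from both sides. A continuous section is \emph{admissible} if, over each interval, it either misses or coincides with each regular marker defined there.
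\end{defn}

The space of sections over a compact interval is separable. So, as for subsets of $\R$, an uncountable ordered family of markers has the above property after countably many members are discarded. By Lemma \ref{lem:markers}, the regular markers defined in a neighborhood of $\lambda$ are dense in the fiber over $\lambda$.

Admissible sections are trapped between these markers. They are therefore equicontinuous, and they extend uniquely to any endpoint of an interval of definition. Admissibility is preserved by limits, concatenations, maxima and minima.

Every point over a compact interval lies on an admissible section over that interval. Indeed, it lies on a section crossing none of finitely many given markers, and one takes a limit along a countable dense family of regular markers. Consequently there is a leftmost admissible section going up from each point, and a rightmost one going down.

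\begin{lemma} \label{lem:corner}
Let $(\rho,\rho')$ be a lower corner. There are points $y,y'$ over $\rho,\rho'$ with the following property. If $s,s'$ are the leftmost sections going up from $w\in(y,y+1]$ and $w'\in(y'-1,y']$, then $s'<s<s'+1$ at all levels just above the corner.
\end{lemma}

\begin{proof}
Two markers through $\rho$ determine a proper line, in each level just above, that stays close to $\rho$. The levels $\rho,\rho'$ are a definite distance apart, so this line is disjoint from the analogous lines for $\rho'$. Hence pairs of markers through $\rho$ do not link pairs through $\rho'$. By density, all regular markers through $\rho$ converge to one point of $\partial\rho'$, and vice versa.

We can thus choose $y,y'$ so that the markers through $(y,y+1)$ converge to $y'$, and those through $(y'-1,y')$ converge to $y$. A regular marker $u$ through $(y,w)$ satisfies $u<s$. It also satisfies $s'\leq u$, since $s'$ is leftmost and $w'\leq y'$. The other inequality is symmetric.
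\end{proof}

The corresponding statement holds for upper corners and rightmost sections.

\begin{defn}
Let $z$ be a point over $\lambda$. The \emph{special section} $s_z$ is defined on all of $L$ by following broken paths away from $\lambda$. It is leftmost when going up, rightmost when going down, and continuous across corners.
\end{defn}

Any two special sections $s,s'$ satisfy $s\leq s'$ everywhere or $s'\leq s$ everywhere. To see this, consider an interval of the broken path between their base levels, with the base of $s$ on the negative side. If the sections meet over this interval, then extremality gives $s\leq s'$ over all of it and just beyond its ends. If they do not meet, they are ordered there by continuity. Lemma \ref{lem:corner} makes the order strict just beyond each corner, so consecutive intervals give the same order. Off the broken path, both sections are continued by the same order-preserving rule.

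The closure of the set of special sections, under pointwise convergence, is thus a complete separable ordered set of admissible sections. Between any two of its elements lies a special section. It is therefore a line. Let $S$ be its quotient by the deck translation, and let $\pi_\lambda:S\to\partial\lambda$ be evaluation. These maps are monotone, of degree one, and $G$-equivariant.

Let $\core(\lambda)\subset S$ be the perfect set on which $\pi_\lambda$ is not locally constant. Define
\[P(\lambda)=\overline{\bigcup_{\kappa\in L^-(\lambda)}\core(\kappa)},\qquad Q(\lambda)=\overline{\bigcup_{\mu\in L^+(\lambda)}\core(\mu)}.\]

\begin{prop} \label{prop:circle}
The circle $S$ has the following properties.
\begin{enumerate}
\item $\pi_\lambda(s)$ is continuous in $(\lambda,s)$. In particular, the set of levels whose core meets a given open interval is open.
\item $P(\lambda)\cup Q(\lambda)=S$.
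\item At a lower corner, $P(\rho)$ and $P(\rho')$ are unlinked. At an upper corner, $Q(\rho)$ and $Q(\rho')$ are unlinked.
\item Let $\pi_\lambda^{-1}(z)=[l,r]$. Then $\pi_\mu$ is constant on $[l,s_z]$ for $\mu>\lambda$, and $\pi_\kappa$ is constant on $[s_z,r]$ for $\kappa<\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) is equicontinuity. (2) holds because distinct sections differ at some level. The closure of the set of special sections based at $\kappa$ contains $\core(\kappa)$, so (3) follows from Lemma \ref{lem:corner}. For (4), the points of $[l,s_z]$ are admissible sections through $z$ that lie weakly to the left of $s_z$. They must agree with $s_z$ above $\lambda$. The second claim is symmetric.
\end{proof}

\subsection{Dead and unborn intervals}

\begin{lemma} \label{lem:split}
Each fiber $\pi_\lambda^{-1}(z)=[l,r]$ contains a point $m$ such that $(l,m)$ misses $Q(\lambda)$ and $(m,r)$ misses $P(\lambda)$. The gaps of $P(\lambda)$ are exactly the nonempty intervals $(m,r)$.
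\end{lemma}

\begin{proof}
For the first claim it suffices to rule out $l<q<p<r$ with $q\in\core(\mu)$, $\mu\in L^+(\lambda)$, and $p\in\core(\kappa)$, $\kappa\in L^-(\lambda)$.

If $\mu\not>\lambda$, take a lower corner with $\lambda\leq\rho$ and $\mu\in L^-(\rho')$. Then $l,p\in P(\rho)$ and $q\in P(\rho')$, so $P(\rho')\subset[l,p]$. The core of $\rho'$ therefore meets $(l,p)$, and so does the core of a level just above the corner. Hence we may assume $\mu>\lambda$. Symmetrically, we may assume $\kappa<\lambda$. Now Proposition \ref{prop:circle}(4) gives $s_z\leq q<p\leq s_z$, a contradiction.

The second claim follows, since $[l,m]\subset P(\lambda)$ by Proposition \ref{prop:circle}(2).
\end{proof}

We keep the notation $l,m,r$ for the rest of the paper. Note that the `dead' interval $[l,m]$ is collapsed by $\pi_\mu$ for every $\mu\geq\lambda$.

\section{The lamination} \label{sec:lamination}

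The lamination in this section is a minimal part of one of the laminations of \cite{Cal06}.

\subsection{Chords}

A \emph{chord} is an unordered pair of distinct points of $S$. It is \emph{visible} at $\lambda$ if its endpoints have distinct images under $\pi_\lambda$, and it then determines a geodesic of $\lambda$. A \emph{frontier chord} of $\kappa$ is the boundary of a gap of $P(\kappa)$. Let $\mathcal C$ be the closure of the set of all frontier chords.

The chords in $\mathcal C$ do not cross. Indeed, given $\lambda\neq\mu$, either their negative sides are nested, or their negative sides are disjoint, or their positive sides are disjoint. In the first case $P(\lambda),P(\mu)$ are nested. In the second they are unlinked. In the third, the gaps of $P(\lambda)$ lie in $Q(\lambda)\subset P(\mu)$.

Let $E\subset S$ be the set of points that are endpoints of at least two chords in $\mathcal C$. It is countable, since the plane does not contain uncountably many disjoint triods.

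\begin{lemma} \label{lem:chords}
Chords in $\mathcal C$ have the following properties.
\begin{enumerate}
\item A chord visible at $\lambda$ has no endpoint in a gap of $P(\lambda)$. If it has an endpoint in a fiber $[l,r]$ of $\pi_\lambda$, and this endpoint is not in $E$, then it lies in $[l,m]$.
\item No chord is visible at both levels of a lower corner.
\item A frontier chord of $\kappa$ is visible only at levels $\lambda>\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
A visible chord with an endpoint in $(m,r)$ would cross the frontier chord $\{m,r\}$. If it ends at $r\neq m$, then $r\in E$. This proves (1).

For (2), $\core(\rho')$ lies in the closure of a gap of $P(\rho)$. A chord visible at $\rho'$ has an endpoint in this gap, so it is not visible at $\rho$.

For (3), $\core(\lambda)$ meets a gap of $P(\kappa)$ and is not contained in its closure. The first fact gives $\lambda\notin L^-(\kappa)$. If $\lambda\not>\kappa$, take a lower corner with $\kappa\leq\rho$ and $\lambda\in L^-(\rho')$. Then $\core(\lambda)$ lies in the closure of one gap of $P(\rho)\supset P(\kappa)$, contradicting the second fact.
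\end{proof}

\subsection{Sheets}

\begin{constr}
Consider the space of pairs $(a,x)$, where $a\in\mathcal C$ and $x$ lies on the geodesic determined by $a$ in some level. It is nonempty: at a lower corner, the frontier chord of $\rho$ enclosing $P(\rho')$ is visible just above the corner. By Proposition \ref{prop:circle}(1), the map $f(a,x)=x$ to $\wt M$ is proper. Local coordinates are given by the chord, the level, and the position along the geodesic. Thus the quotient by $G$ is a compact abstract lamination by surfaces, with ordered transversals.

A leaf $A$ upstairs is given by a chord together with a component $V(A)$ of the open set of levels at which the chord is visible. It is a union of geodesics $A_\lambda$, $\lambda\in V(A)$. It is a plane, and $f$ embeds it properly.

Pass to a minimal sublamination. This is not a compact leaf, since such a leaf would be a $\pi_1$-injective closed surface with a nonsingular foliation. Next, identify leaves with the same image under $f$. In each transversal this collapses closed intervals. The quotient $\Lambda$ is minimal and, for the same reason, is not a compact leaf. So its transversals are perfect, and only adjacent pairs of leaves have been identified. We call the leaves of $\wt\Lambda$ \emph{sheets}.

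Distinct sheets may share geodesics, so we perturb $f$. The geodesics do not cross, so near $f(\Lambda)$ there is a leafwise smooth line field $\mathcal V$ tangent to $\F$ and transverse to them. Cover $f(\Lambda)$ by finitely many small boxes, with a Lipschitz partition of unity $\chi_i$. Choose a strictly increasing continuous function $u_i$ on the ordered set of plaques through the $i$th box. Move $(A,x)$ along $\mathcal V$ by $\sum\chi_i(x)u_i(A)$, each term being directed by the order in its box. If the $u_i$ are small, this is strictly monotone along each segment of $\mathcal V$, hence an embedding. It preserves levels.
\end{constr}

From now on $\Lambda$ is embedded in $M$, and $A_\lambda$ denotes either the geodesic or the corresponding line in $A$. Distances within a level are always measured between the unperturbed geodesics.

The sheets are properly embedded planes, and each meets a short segment of $\mathcal V$ at most once. So the leaves of $\Lambda$ are $\pi_1$-injective, the complementary regions are irreducible, and there are no monogons. That is, $\Lambda$ is essential \cite{GO89}.

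There is no transverse invariant measure on $\Lambda$. Such a measure would have Euler characteristic zero, since the leaves are foliated by lines. Rational approximation on an essential branched surface would then give an incompressible torus or Klein bottle. By \cite{Cal01,Can93}, we can therefore give the sheets a continuous $G$-invariant family of hyperbolic metrics, and Lemma \ref{lem:markers} applies to $\Lambda$.

\begin{lemma} \label{lem:generic}
One of the following holds.
\begin{enumerate}
\item[(I)] All but countably many sheets have chords with no endpoint in $E$.
\item[(II)] Before the identification of leaves, every point of the minimal lamination has a neighborhood in which all chords share exactly one endpoint.
\end{enumerate}
In either case, every point has a transversal neighborhood in which all but countably many sheets are \emph{generic}, in the following sense. If $B,B'$ are generic, $\lambda<\mu$ lie in $V(B)\cap V(B')$, and corresponding ends of $B_\lambda,B'_\lambda$ are asymptotic, then so are these ends of $B_\mu,B'_\mu$.
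\end{lemma}

\begin{proof}
Along a transversal, each endpoint of the chord varies monotonically. If neither is constant on any open set, we have (I). Otherwise the local condition in (II) holds on a nonempty open invariant saturated set, hence everywhere by minimality. The other endpoint then varies injectively.

So after discarding countably many sheets, corresponding endpoints are either equal in $S$ or both outside $E$. In the latter case, if they lie in one fiber of $\pi_\lambda$, they lie in its dead interval by Lemma \ref{lem:chords}(1).
\end{proof}

\section{A flow on the lamination} \label{sec:flow}

\subsection{The bottom of a sheet}

By Lemma \ref{lem:chords}(2), $V(A)$ contains no lower corner. Thus each level of $V(A)$ is the top of a unique maximal descending interval in $V(A)$, its \emph{descending ray}. Any two of these rays eventually agree. We call a level \emph{low} if it is far down such a ray.

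Let $H_A(\lambda)\subset A$ be the closed half-plane on the negative side of $A_\lambda$. Every point outside it has level greater than $\lambda$. These half-planes decrease along a descending ray and have empty intersection. Their closures in $A\cup\partial A$ therefore intersect in a nonempty connected closed set $Z(A)\subset\partial A$.

\begin{defn}
A \emph{fence} in $A$ is a complete geodesic $\sigma$ of $A$ whose ends are endpoints of markers over transversals meeting $A$ in their interiors.
\end{defn}

By Lemma \ref{lem:markers}, the ends of a fence can be chosen in any two open arcs. Take the marker width for $\Lambda$ sufficiently small. For all sheets $B$ in a transversal neighborhood of $A$, nearest point projection within levels then carries $\sigma$ to an embedded quasigeodesic $\sigma_B\subset B$. These copies meet the same levels, corresponding points on them are less than $1$ apart, and their endpoints vary continuously with $B$.

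\begin{lemma} \label{lem:escape}
Let $\lambda_0$ be a level met by $\sigma$. For some sheet $B$ in this neighborhood, the descending ray from $\lambda_0$ in $V(B)$ contains a level not met by $\sigma$.
\end{lemma}

\begin{proof}
Suppose not. The levels met by $\sigma$ lie in every $V(B)$, so all these sheets have the same descending ray $\mathcal R$. At each level of $\mathcal R$, their geodesics come within distance $1$ of each other.

Choose five of the sheets, $B_1<\dots<B_5$. Approximating the chord of $B_3$, we find a frontier chord $a$, of some level $\kappa$, lying between the chords of $B_2$ and $B_4$. It is visible throughout $\mathcal R$. By Lemma \ref{lem:chords}(3), $\mathcal R\subset(\kappa,\lambda_0]$. Let $\nu\geq\kappa$ be the lower endpoint of $\mathcal R$ in $[\kappa,\lambda_0]$. The endpoints of $a$ lie in $P(\kappa)\subset P(\nu)$.

By maximality of $\mathcal R$, the chords of the $B_i$ are not visible at $\nu$. So as $\lambda$ decreases to $\nu$, each geodesic $(B_i)_\lambda$ converges to a point of $\partial\nu$. These geodesics remain close, so it is the same point $z$ for all $i$. Let $[l,r]=\pi_\nu^{-1}(z)$. The chord of $B_i$ bounds an arc $I_i\subset[l,r]$. This arc meets $(m,r)$, since the chord is visible above $\nu$.

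If $I_1$ and $I_5$ had disjoint interiors, one endpoint of $a$ would lie between them, inside $(m,r)$. This is impossible. So all the arcs are nested, say $I_1\subset\dots\subset I_5$. The arc of $a$ containing $I_1$ meets $(m,r)$ and has no endpoint there, so it contains $(m,r)$.

Hence the chords of $B_4$ and $B_5$ both join $r$ to a point of $[l,m]$. They determine the same geodesics at all levels above $\nu$, and these include all of $V(B_4)$ and $V(B_5)$. So $B_4=B_5$, a contradiction.
\end{proof}

\begin{prop} \label{prop:point}
For every sheet $A$, the set $Z(A)$ is a single point $\xi(A)$.
\end{prop}

\begin{proof}
Take a fence, a sheet $B$ and a level $\nu$ as in Lemma \ref{lem:escape}. For every $B'$ near $B$ we have $\nu\in V(B')$, and $H_{B'}(\nu)$ lies on one side of $\sigma_{B'}$. So there are $\theta>0$ and a nonempty open subset of $\wt\Lambda$ from each point of which $Z$ misses a visual angle of at least $\theta$.

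By minimality, every point of every sheet is within bounded distance of a translate of this open set. If $Z(A)$ contained an arc, this would fail at points of $A$ far out towards that arc.
\end{proof}

\begin{lemma} \label{lem:positive}
Suppose $g\in G\setminus\{1\}$ preserves $A$ and has $\xi(A)$ as its repelling fixed point. Then $g\lambda>\lambda$ for all low levels $\lambda\in V(A)$.
\end{lemma}

\begin{proof}
For low $\lambda$, the levels $\lambda$ and $g\lambda$ lie on one descending ray. The closure of $H_A(\lambda)$ misses the attracting point of $g$, so $g$ cannot map $H_A(\lambda)$ into itself.
\end{proof}

\subsection{Forward stability}

Let $X$ be the unit speed flow on $\wt\Lambda$ along the geodesics emanating from $\xi(A)$ in each sheet $A$. For sheets $A,B$, define
\[T(A,B)=\{x\in A_\lambda:\ \lambda\in V(A)\cap V(B),\ d_\lambda(x,B_\lambda)\leq1\}.\]

\begin{prop} \label{prop:stable}
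The flow $X$ has the following properties.
\begin{enumerate}
\item $\xi$ is continuous, so $X$ descends to a continuous flow on $\Lambda$.
\item Let $U$ be a neighborhood of $\xi(A)$ in $A\cup\partial A$. Then $A\setminus U\subset T(A,B)$ for all $B$ near $A$.
\item There is $\delta>0$ such that if $x\in A$ is within distance $\delta$ of $B$ in $\wt M$, then the forward orbit of the unit ball about $x$ in $A$ lies in $T(A,B)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a fence $\sigma$ cutting off an arbitrarily small neighborhood of $\xi(A)$. Call this its narrow side, and the other its wide side. By Proposition \ref{prop:point}, there is a level $\nu$ with $H_A(\nu)$ in the interior of the narrow side. For $B$ near $A$, we have $\nu\in V(B)$, and $\sigma_B$ meets only levels above $\nu$. Hence $H_B(\nu)$ lies on the narrow side of $\sigma_B$. This proves (1).

We claim that for $B,B'$ near $A$, the wide side of $\sigma_B$ lies in $T(B,B')$. By taking limits, we may assume that $B,B'$ are generic. Suppose a point $x$ on the wide side is not in $T(B,B')$. Its level $\lambda$ is greater than $\nu$. We will join $x$ to $B_\nu$ by a path in $B\setminus T(B,B')$. This is a contradiction, since the path must cross $\sigma_B\subset T(B,B')$.

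Suppose first that $\lambda\notin V(B')$. Then $[\nu,\lambda]\cap V(B')=[\nu,\mu)$ for some $\mu$. Descend in $B$ from $x$ to a point at level $\mu$. The geodesics of $B'$ leave every compact set as the level increases to $\mu$, so we can descend slightly further without entering $T(B,B')$. Thus we may assume $\lambda\in V(B')$.

Distance to $B'_\lambda$ is a convex function on $B_\lambda$. Move along $B_\lambda$ in a direction in which it increases. The corresponding ends of $B_\lambda$ and $B'_\lambda$ are not asymptotic. By Lemma \ref{lem:generic}, they are not asymptotic at any level of the compact interval $[\nu,\lambda]$. So after moving far enough along this end, we can descend to level $\nu$ outside $T(B,B')$. This proves the claim.

The claim gives (2). Given $x\in A$, choose $\sigma$ far from the forward orbit of the ball of radius $2$ about $x$. Then the claim and (1) give the conclusion of (3) for all points and sheets in a neighborhood of $x$. Compactness of $\Lambda$ provides a uniform $\delta$.
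\end{proof}

\begin{cor} \label{cor:separate}
Suppose points $x_n\in A$ converge to $\xi(A)$ within distance $\frac12$ of an orbit, and each is within distance $\delta$ of $B$. Then $A=B$.
\end{cor}

\begin{proof}
All orbits in $A$ are backward asymptotic. So the forward orbits of the unit balls about the $x_n$ cover $A$, and $T(A,B)=A$. Geodesics at bounded distance coincide. Hence $f(A)\subset f(B)$, and these properly embedded planes are equal.
\end{proof}

\section{Complementary regions} \label{sec:regions}

\subsection{Polygon bundles}

\begin{lemma} \label{lem:polygons}
$\Lambda$ has finitely many complementary regions, possibly none. Each is a bundle over the circle of ideal polygons with at least two sides. Each boundary leaf is an annulus whose closed geodesic is an orbit of $X$.
\end{lemma}

\begin{proof}
Outside a compact set, the completed complement of $\Lambda$ is an interval bundle with fibers along $\mathcal V$ of length less than $\delta$. By Corollary \ref{cor:separate}, no region lies entirely in this part. So there are finitely many regions.

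The stabilizer of a sheet $A$ is discrete, torsion-free, has no parabolic elements, and fixes $\xi(A)$. It is thus trivial, or cyclic with an orbit of $X$ as its axis. For a boundary sheet it preserves sides, hence orientation. It is nontrivial, since otherwise a backward orbit would eventually stay in the thin part, contradicting Corollary \ref{cor:separate}.

So the boundary leaves are annuli, and their ends are paired by the interval bundle. Cutting off these cusps leaves a compact irreducible $\pi_1$-injective core with torus boundary. As $M$ is atoroidal, the core is a solid torus. There are at least two sides because there are no monogons.
\end{proof}

\subsection{Directions of the boundary orbits}

Let $\Pi$ be a complementary region of $\wt\Lambda$. We call its boundary sheets its \emph{sides}. Let $g$ generate the subgroup preserving every side. For each side $A$, let $g_A\in\{g,g^{-1}\}$ be the element that translates away from $\xi(A)$.

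\begin{prop} \label{prop:coherent}
$g_A$ is the same for all sides of $\Pi$.
\end{prop}

\begin{proof}
Call two sides $A,A'$ \emph{opposed} if $g_A\neq g_{A'}$ and $V(A)\cap V(A')\neq\varnothing$. Adjacent sides have levels in common, so it suffices to show that no pair is opposed.

Suppose $A,A'$ are opposed. Let $\mathcal R$ be the maximal descending interval in $V(A)\cap V(A')$ from a given common level. This intersection is connected and has no lower corner, so $g$ preserves the lower end of $\mathcal R$. We will find an opposed pair with a common level below all of $\mathcal R$.

By Lemma \ref{lem:positive}, $\mathcal R$ is not the full descending ray of both sheets. Suppose it has a lower endpoint $\rho\in V(A)$. This endpoint is unique in $V(A)$, so $g\rho=\rho$, and $A_\rho$ is the axis $c$ of $g$ in $\rho$. Points of $\rho$ far from $c$ are far from the core of $\Pi$, so $\Pi\cap\rho$ contains no half-plane. There is therefore a second side $A''$ with $A''_\rho=c$. It is not $A'$, because $\rho\notin V(A')$.

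As $\lambda\in\mathcal R$ decreases to $\rho$, the geodesics $A_\lambda,A''_\lambda$ converge to $c$, while $A'_\lambda$ leaves every compact set. The set $\Pi\cap\lambda$ is connected, since a sheet separating it would separate $\Pi$. So none of the three geodesics separates the other two. It follows that $A'_\lambda$ lies between the ends of $A_\lambda$ and $A''_\lambda$ that converge to one endpoint $z$ of $c$. In particular,
\begin{equation} \label{eq:birth}
\text{these ends are not asymptotic for $\lambda$ just above $\rho$.}
\end{equation}

This excludes case (II) of Lemma \ref{lem:generic}. In that case the shared endpoint is locally constant on a compact lamination, so it agrees across each cusp of $\Pi$. The three geodesics would have a common endpoint, and one would separate the other two. So we are in case (I).

No level just above $\rho$ is fixed by $g$, since such a level would contain distinct $g$-invariant geodesics. Let $h\in\{g,g^{-1}\}$ be the element moving these levels up. Then $h^{-n}\lambda\to\rho$. Applying $h^n$, we see that $A_\lambda$ and $A''_\lambda$ approach each other along the attracting end of $h$ on $c$. By \eqref{eq:birth}, $z$ is the repelling end of $h$.

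We claim that $g_A=h$ or $g_{A''}=h$. Otherwise, the end of $c$ at $z$ points away from $\xi$ in both sheets. Take sheets $B,B''$ near $A,A''$ whose chords have no endpoint in $E$. By Proposition \ref{prop:stable}(2), both $B_\rho$ and $B''_\rho$ end at $z$. By Lemma \ref{lem:chords}(1), the corresponding endpoints in $S$ lie in the dead interval of $\pi_\rho^{-1}(z)$. The endpoints for $A$ and $A''$ lie between them, hence are identified at every level above $\rho$. This contradicts \eqref{eq:birth} and proves the claim.

We can arrange that $g_A=h^{-1}$. Indeed, if $\mathcal R$ is the full descending ray of $A'$, then $g_{A'}=h$ by Lemma \ref{lem:positive}. If not, the roles of $A$ and $A'$ are symmetric, and we exchange them if necessary. The claim now shows that $A,A''$ are opposed, with common level $\rho$.

Repeat the argument for this pair, starting at $\rho$. No pair can recur, since its set of common levels is connected and we have descended out of it. As there are finitely many sides, this is a contradiction.
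\end{proof}

\section{Constructing the pseudo-Anosov flow} \label{sec:collapse}

\subsection{Collapsing the complementary regions}

\begin{constr}
The closed orbits divide the boundary leaves of $\Lambda$ into half-cylinders, which are paired by the cusps. Let $H,H'$ be a pair. Projection across the cusp extends to a homeomorphism $p:H\to H'$, which is asymptotically an isometry.

Lift $p$ to an equivariant quasi-isometry of half-planes. By Proposition \ref{prop:coherent}, its boundary map takes $\xi$ to $\xi$. It therefore matches the oriented orbits of the two half-planes, by matching their forward endpoints. Far out in the cusp, the image of an orbit under $p$ is arbitrarily close to the matching orbit.

Project onto the matching orbits there, and average along orbits to make the map strictly increasing. Extend over the remaining compact part by a partition of unity, using that increasing maps between lines form a convex set. This gives a homeomorphism $q:H\to H'$ that preserves oriented orbits and satisfies $d_{H'}(p(x),q(x))\to0$ at infinity. On the closed orbits, we require $q$ to commute with a fixed fibration of the complementary region over the circle. The gluings around a polygon then compose to the identity.

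Let $M'=\Lambda/q$. Since $d(x,q(x))\to0$ at infinity, the equivalence relation is closed. Its classes have at most $n$ points, for some $n$. The orbits of $X$ descend to a family of oriented curves filling the compact metrizable space $M'$.
\end{constr}

\begin{lemma} \label{lem:manifold}
These curves are the orbits of a continuous flow $\phi$, and $M'$ is homeomorphic to $M$.
\end{lemma}

\begin{proof}
A convergent sequence in $M'$ lifts, along a subsequence, to a convergent sequence in $\Lambda$. The orbit segments through these points then converge. So the curves form a regular family in Whitney's sense. By \cite{Whi33}, they are the orbits of a flow with local cross sections.

We check that the cross sections are surfaces. A cross section of $X$ has the form $C\times I$, with $C\subset\R$ perfect and $I$ an interval. Across the small gaps of $C$, the map $q$ identifies adjacent copies of $I$ by increasing partial homeomorphisms. These tend to the identity as the gaps shrink. Join identified points by straight segments in $\R\times I$. This gives an upper semicontinuous decomposition into points and arcs, whose quotient is a surface by Moore's theorem \cite{Moo25}. At a point of a boundary leaf we obtain a half-disc in the same way. Two half-discs are glued along their boundaries or, at a boundary orbit, several are glued cyclically along half-boundaries. Thus $M'$ is a closed 3-manifold.

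Each completed complementary region is a union of products $H\times[0,1]$ and a bundle of compact polygons whose vertices trace the boundary orbits. The maps $p$ and $q$ are isotopic by an isotopy that becomes arbitrarily small at infinity. So we can choose the product fibers to join $x$ to $q(x)$ and to have diameters tending to $0$. Collapsing the fibers and polygons gives a map $M\to M'$ with connected point preimages, which is therefore $\pi_1$-surjective. It is also $\pi_1$-injective, since it pulls the $G$-covering $\wt\Lambda/q\to M'$ back to $\wt M$. By geometrization and Mostow rigidity, it is homotopic to a homeomorphism.
\end{proof}

\begin{lemma} \label{lem:isexpansive}
$\phi$ is expansive.
\end{lemma}

\begin{proof}
We work in $\wt M'=\wt\Lambda/q$. A \emph{leaf} of $\wt M'$ is the image of a non-boundary sheet, or of all the sides of one complementary region. Each sheet separates $\wt M$ and meets a chart once. So points of one leaf that are close in $\wt M'$ are close in the leaf, uniformly. By compactness, the preimage in $\wt\Lambda$ of a sufficiently small set is a union of at most $n$ sets of diameter less than $\delta$.

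Suppose two orbits $o,o'$ stay very close for all time, after reparametrization. If they lie in one leaf, they stay close in that leaf. Distinct orbits in a leaf diverge in forward time, so $o$ and $o'$ agree up to a small time shift.

Otherwise, infinitely many non-boundary sheets separate them. Choose $n+1$ of these. Each chosen sheet $A$ contains a point $x_A(t)$ very close to $o(t)$, for every $t$. By uniform continuity, $x_A(t)$ is a pseudo-orbit of $X$ in $A$ with very small jumps. The backward flow contracts horocycles uniformly. So as $t\to-\infty$, the points $x_A(t)$ converge to $\xi(A)$ within distance $\frac12$ of an orbit.

For each $t$, two of these $n+1$ points are within distance $\delta$ in $\wt M$. The same pair occurs for a sequence $t\to-\infty$, contradicting Corollary \ref{cor:separate}.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:positive}]
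Let $\F$ be any cooriented taut foliation on $M$. If it has no transverse invariant measure, it satisfies the hypothesis of Lemma \ref{lem:markers}.

If it has one, then $b_1(M)>0$ by tautness, and $M$ has a cooriented taut foliation of finite depth \cite{Gab83}. We use this foliation instead. Its minimal sets are compact leaves, which come in finitely many parallel families. After replacing each family by a product band of positive thickness, the hypothesis of Lemma \ref{lem:markers} again holds.

If the foliation is $\R$-covered, both theorems follow from Theorem \ref{thm:Rcovered}. Otherwise it has a lower corner, after possibly reversing the coorientation. Lemmas \ref{lem:manifold} and \ref{lem:isexpansive} give an expansive flow $\phi$ on $M$ without fixed points. Theorem \ref{thm:main} now follows from Theorem \ref{thm:expansive}.

A closed orbit of $\phi$ has a positive multiple that is the image of a closed orbit of $X$. The corresponding element $g\in G$ preserves a sheet $A$ and translates away from $\xi(A)$. By Lemma \ref{lem:positive}, $g\lambda>\lambda$ for some level $\lambda$, so $g$ is represented by a positive closed transversal. If we reversed the coorientation, we reverse the flow. This proves Theorem \ref{thm:positive}.
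\end{proof}

\section{Discussion and further questions} \label{sec:questions}

\subsection{Almost transversality}

The lamination $\Lambda$ is transverse to $\F$ and collapses to the unstable foliation of $\phi$. By Proposition \ref{prop:point}, each orbit of $X$ crosses every sufficiently low line of its sheet with algebraic intersection number one. This suggests an approach to the rest of Conjecture \ref{conj:CT}.

\begin{quest}
Is $\phi$ almost transverse to the foliation from which it is constructed?
\end{quest}

One would have to isotope the orbits within sheets until they ascend, compatibly with the collapse. Adjacent sides of a complementary region can have different descending rays, and this is where a dynamic blow-up should enter.

\subsection{Birkhoff sections}

Exchanging left and right in Section \ref{sec:circle} produces a second flow. A closed hyperbolic 3-manifold carries only finitely many pseudo-Anosov flows \cite{GL26}, so only finitely many flows arise as $\F$ varies.

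\begin{quest}
When do the two constructions give the same flow? Can one read off from $\F$ whether either flow has a Birkhoff section with all boundary components of one sign?
\end{quest}

\begin{thebibliography}{LMT25}

\bibitem[AT24]{AT24} I. Agol and C. C. Tsang, \emph{Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications}, Algebr. Geom. Topol. 24 (2024).

\bibitem[BFP23]{BFP23} T. Barthelm\'e, S. Fenley, and R. Potrie, \emph{Collapsed Anosov flows and self orbit equivalences}, Comment. Math. Helv. 98 (2023).

\bibitem[Bru95]{Bru95} M. Brunella, \emph{Surfaces of section for expansive flows on three-manifolds}, J. Math. Soc. Japan 47 (1995).

\bibitem[Buc26]{Buc26} E. Buckminster, \emph{Cannon--Thurston maps for Anosov foliations}, arXiv:2604.21201.

\bibitem[Cal00]{Cal00} D. Calegari, \emph{The geometry of $\R$-covered foliations}, Geom. Topol. 4 (2000).

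\bibitem[Cal01]{Cal01} D. Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. 1 (2001).

\bibitem[Cal03]{Cal03} D. Calegari, \emph{Foliations with one-sided branching}, Geom. Dedicata 96 (2003).

\bibitem[Cal06]{Cal06} D. Calegari, \emph{Promoting essential laminations}, Invent. Math. 166 (2006).

\bibitem[CD03]{CD03} D. Calegari and N. Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. 152 (2003).

\bibitem[Can93]{Can93} A. Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

\bibitem[CF23]{CF23} A. Chanda and S. Fenley, \emph{Leafwise quasigeodesic foliations in dimension three and the funnel property}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem[Chr93]{Chr93} J. Christy, \emph{Branched surfaces and attractors I: Dynamic branched surfaces}, Trans. Amer. Math. Soc. 336 (1993).

\bibitem[Fen02]{Fen02} S. Fenley, \emph{Foliations, topology and geometry of 3-manifolds: $\R$-covered foliations and transverse pseudo-Anosov flows}, Comment. Math. Helv. 77 (2002).

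\bibitem[FL25]{FL25} S. Frankel and M. Landry, \emph{From quasigeodesic to pseudo-Anosov flows}, preprint, 2025.

\bibitem[Fri83]{Fri83} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983).

\bibitem[Gab83]{Gab83} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

\bibitem[GL26]{GL26} D. Gabai and L. Q. Li, \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds}, arXiv:2610.24190.

\bibitem[GO89]{GO89} D. Gabai and U. Oertel, \emph{Essential laminations in 3-manifolds}, Ann. of Math. 130 (1989).

\bibitem[IM90]{IM90} T. Inaba and S. Matsumoto, \emph{Nonsingular expansive flows on 3-manifolds and foliations with circle prong singularities}, Japan. J. Math. 16 (1990).

\bibitem[LMT25]{LMT25} M. Landry, Y. Minsky, and S. Taylor, \emph{Simultaneous universal circles}, preprint.

\bibitem[MZ26]{MZ26} T. Massoni and J. Zung, \emph{Ziggurats, taut foliations, and contact structures}, arXiv:2608.30031.

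\bibitem[Moo25]{Moo25} R. L. Moore, \emph{Concerning upper semi-continuous collections of continua}, Trans. Amer. Math. Soc. 27 (1925).

\bibitem[Mos92]{Mos92} L. Mosher, \emph{Dynamical systems and the homology norm of a 3-manifold I}, Duke Math. J. 65 (1992).

\bibitem[Mos96]{Mos96} L. Mosher, \emph{Laminations and flows transverse to finite depth foliations}, preprint, 1996.

\bibitem[Pat93]{Pat93} M. Paternain, \emph{Expansive flows and the fundamental group}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem[Sac65]{Sac65} R. Sacksteder, \emph{Foliations and pseudogroups}, Amer. J. Math. 87 (1965).

\bibitem[Sha20]{Sha20} M. Shannon, \emph{Dehn surgeries and smooth structures on 3-dimensional transitive Anosov flows}, PhD thesis, Universit\'e de Bourgogne, 2020.

\bibitem[Thu97]{Thu97} W. Thurston, \emph{Three-manifolds, foliations and circles, I}, arXiv:math/9712268.

\bibitem[Tsa22]{Tsa22} C. C. Tsang, \emph{Constructing Birkhoff sections for pseudo-Anosov flows with controlled complexity}, arXiv:2206.09586.

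\bibitem[Whi33]{Whi33} H. Whitney, \emph{Regular families of curves}, Ann. of Math. 34 (1933).

\end{thebibliography}

\end{document}
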